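\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\hh}{\hat{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}
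\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Variation of the regulator and degenerate fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a family of abelian varieties over a curve $B$, defined over $\Qbar$, with geometrically simple generic fiber, and let $P_1,\ldots,P_m$ be independent sections. In his 1998 ICM address, Zhang conjectured that in relative dimension at least $2$ the regulator of $P_{1,t},\ldots,P_{m,t}$ is bounded away from zero for all but finitely many $t\in B(\Qbar)$. We prove this when the sections remain independent in the partially degenerate fibers of the family. The relative dimension and the rank $m$ are arbitrary, and no extra endomorphisms are needed. The theorem applies to the full Mordell--Weil group of a sufficiently general pencil of plane curves of degree at least $4$. The proof combines an interpolation determinant with the geometry of the limiting distribution of small points near a singular fiber.
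\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a smooth projective curve over $\Qbar$, and let $A\to B^\circ$ be an abelian scheme of relative dimension $g$ over a dense open subset. A symmetric, relatively ample line bundle determines a N\'eron--Tate height $\hh_t$ on each fiber $A_t$, and a geometric N\'eron--Tate height $\hh_A$ on the group of sections. Fix a Weil height $h$ on $B$ of degree $1$. For sections $P_1,\ldots,P_m$, we are interested in the regulator
$$R(t)=\det\big(\langle P_{i,t},P_{j,t}\rangle_t\big)_{i,j},\qquad t\in B^\circ(\Qbar),$$
where $\langle\ ,\ \rangle_t$ is the bilinear form attached to $\hh_t$. Silverman \cite{Si} proved that
\begin{equation}\label{limit}
\hh_t(P_t)/h(t)\longrightarrow \hh_A(P)\quad\text{as } h(t)\to\infty
\end{equation}
for each section $P$. So if $A$ has no constant part and the $P_i$ are independent, then $R(t)$ is large at parameters of large height. This leaves infinitely many parameters of bounded height. Zhang \cite[\S4]{Z2} conjectured that, for a simple generic fiber of dimension $g\geq 2$, there is a $c>0$ for which $\{t: R(t)<c\}$ is finite. The case $m=1$ is recalled as Conjecture 1.5 in the article \cite{DM1} of DeMarco and Mavraki, and it was later absorbed into the relative Bogomolov conjecture \cite{DGH}.

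We prove Zhang's statement, for every $g$ and $m$, under a hypothesis at the singular fibers. After passing to a finite cover of $B$, the family extends to a semiabelian scheme $\cG\to B$, whose fibers are extensions
$$1\to T_\gamma\to G_\gamma\to A_\gamma\to 0$$
of an abelian variety by a torus. We say that $\gamma\in B(\Qbar)$ is {\em partially degenerate} if both $T_\gamma$ and $A_\gamma$ have positive dimension. For example, in a family of Jacobians of genus at least $2$, an irreducible curve with one node gives a partially degenerate fiber. Every section has a nonzero multiple which extends to $\cG$, so there is a linear specialization map
$$\spe_\gamma: A(B^\circ)\otimes\bR\to G_\gamma(\Qbar)\otimes\bR .$$
We say that $P_1,\ldots,P_m$ are {\em independent at the boundary} if, for every nonzero $(n_i)\in\bZ^m$, there is a partially degenerate $\gamma$ with $\spe_\gamma(\sum n_iP_i)\neq 0$. This does not depend on the choice of cover. For $m=1$ it means that the section has infinite order in some partially degenerate fiber of the N\'eron model.

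\begin{theorem}\label{main}
Let $A\to B^\circ$ be an abelian scheme over a curve, defined over $\Qbar$, with geometrically simple generic fiber. Let $P_1,\ldots,P_m$ be sections which are independent at the boundary. There is a constant $c>0$ such that, for all but finitely many $t\in B^\circ(\Qbar)$,
$$\hh_t(n_1P_{1,t}+\cdots+n_mP_{m,t})\ \geq\ c\,(n_1^2+\cdots+n_m^2)\,\max\{1,h(t)\}$$
for all $(n_1,\ldots,n_m)\in\bZ^m$. In particular, the set $\{t: R(t)<c^m\}$ is finite.
\end{theorem}

Neither the constant nor the exceptional set depends on the integers $n_i$. To obtain this uniformity one has to treat all the real directions in the Mordell--Weil group, and not only the rational ones. Extend $P\mapsto\hh_t(P_t)$ to a quadratic form on $A(B^\circ)\otimes\bR$, and write $h_X(t)$ for its value at $X$.

\begin{theorem}\label{real}
Let $A\to B^\circ$ be as in Theorem \ref{main}, and let $X\in A(B^\circ)\otimes\bR$. If there is an infinite sequence of distinct points $t_n\in B^\circ(\Qbar)$ with $h_X(t_n)\to0$, then $\spe_\gamma(X)=0$ for every partially degenerate $\gamma$.
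\end{theorem}

Theorem \ref{main} gives a common extension of the Zilber--Pink and Bogomolov statements for the curve traced by $(P_1,\ldots,P_m)$ in the fibered power $A^m$.

\begin{cor}\label{ZP}
Under the hypotheses of Theorem \ref{main}, there is a $c>0$ such that only finitely many $t\in B^\circ(\Qbar)$ admit a decomposition $P_{i,t}=x_i+y_i$ in $A_t(\Qbar)$ with $x_1,\ldots,x_m$ linearly dependent over $\bZ$ and $\sum_i\hh_t(y_i)<c$.
\end{cor}

The hypothesis of Theorem \ref{main} involves only finitely many algebraic points, and it is often easy to check. We give an explicit example in genus $2$ in Section \ref{examples}, where we also prove the following.

\begin{cor}\label{pencils}
Let $K$ be a number field, and let $F_0$ be a ternary form of degree $d\geq4$ over $K$ defining a curve whose only singularity is one node. For all forms $F_1$ of degree $d$ over $K$ outside a thin set, the conclusion of Theorem \ref{main} holds for a basis, modulo torsion, of the Mordell--Weil group over $\Qbar(t)$ of the Jacobian of $F_0+tF_1=0$.
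\end{cor}

Earlier lower bounds of this kind for non-isotrivial families concern products of elliptic curves. DeMarco and Mavraki \cite{DM1} treated one section of a product of elliptic surfaces, and K\"uhne \cite{Ku} extended this to subvarieties of any dimension. In \cite{DM2}, DeMarco and Mavraki introduced real points of the Mordell--Weil group into the problem, and proved an analogue of Corollary \ref{ZP} for two relations on an elliptic surface. These arguments compare two height functions which have the same small points. If the generic fiber has Picard number one, a section provides only one height function, and there is nothing to compare it with. For simple families, Masser and Zannier \cite{MZ}, Barroero and Capuano \cite{BC}, and Gao and Habegger \cite{GH} proved finiteness theorems for exact relations, using o-minimality. Carney \cite{Ca} reduced the case $m=1$ of Zhang's conjecture to the bigness of an adelic line bundle, and Ge \cite[Theorem 9.5]{Ge} obtained a height bound for the parameters of small regulator.

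We do not settle Zhang's conjecture in general. Our theorems say nothing about a family with no partially degenerate fiber, or about a section which is torsion in all such fibers. Remark \ref{limits} explains where the proof uses the hypothesis.

\bigskip\noindent{\bf Comments on the proof.}
A real point $X$ with a small sequence defines a product formula on the function field of $B$. For this product formula, the sections which approximate the line $\bR X$ have small height. A determinant argument shows that such sections cannot avoid a definite part of the fiber over any set of places of positive measure. We then find, near $\gamma$, a set of places at which they do. When $X$ has nonzero image in $A_\gamma$, the point $\gamma$ itself is such a place. The main difficulty arises when $X$ specializes into the torus with unit coordinates. Then only the archimedean places are available, and the linear relation that we find among the Betti coordinates of $X$ has real coefficients $(a_1,\ldots,a_g)$. It becomes an integral relation for the point $(a_1X,\ldots,a_gX)$ of $A^g$. That relation holds to precision $\varepsilon$ on a set of measure about $|\log\varepsilon|^{-2}$, which contradicts the polynomial bound from the determinant.

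Several of the tools come from elsewhere. The product formula attached to a metrized line bundle is due to Moriwaki \cite{Mo}. Bad reduction is used to bound heights from below by Hindry and Silverman \cite{HS} and by Gubler \cite{Gu}. Bases of sections like those in Lemma \ref{basis}, and their determinants, appear in work of Looper \cite{Lo}. The passage from Theorem \ref{real} to Theorem \ref{main} follows \cite{DM2}.

\section{Variation of canonical height}\label{variation}

\subsection{The set up}\label{setup}
Our statements are unaffected by a finite base change, by an isogeny, or by a change of the symmetric ample line bundle. Indeed, the last two operations change $\hh_t$ by a factor which is bounded above and below independently of $t$; see \cite[\S5.1]{DM1}. We may therefore make the following assumptions.

The family $A$ has a principal polarization $\lambda$ and a full level $12$ structure. It then extends to a semiabelian scheme $\cG\to B$. All of our data are defined over a number field $K$, including the points of $B\setminus B^\circ$ and splittings of the tori $T_\gamma$. We put $k=K(B)$. All endomorphisms of the generic fiber, and hence all abelian subvarieties of its powers, are defined over $k$. The generic fiber is geometrically simple and some $T_\gamma$ is nontrivial, so $A$ has no constant part. Thus $A(k)$ is finitely generated, and $\|X\|=\hh_A(X)^{1/2}$ is a Euclidean norm on $A(k)\otimes\bR$. We fix a torsion-free subgroup $\Lambda\subset\cG(B)$ of finite index in $A(k)$, and write $\Lambda_\bR=A(k)\otimes\bR$.

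We use the line bundle $\cL=(\mathrm{id},\lambda)^*\mathcal P^{\otimes2}$, where $\mathcal P$ is the Poincar\'e bundle. It represents the polarization $4\lambda$, so it is very ample and projectively normal on each fiber. It extends to $\cG$, with $[n]^*\cL=\cL^{n^2}$, and its restriction to $G_\gamma$ is the pullback of the corresponding bundle on $A_\gamma$. Over a complete valued field, $\cL$ always carries its canonical metric. We also write $\cL$ for the product bundle on a power $A^e$. For a symmetric matrix $Y$ and a vector $w$, we put $Y[w]=w^{T}Yw$.

\subsection{Uniformization}\label{unif}
We recall the non-archimedean theory from \cite{BL}; see also \cite{FRSS}. Let $\mathsf A$ be a principally polarized abelian variety of dimension $g$ over a complete, algebraically closed, non-archimedean field. There is an extension
$$1\to\mathbb G_m^s\to E\xrightarrow{\ q\ }\mathsf B\to0,$$
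with $\mathsf B$ of good reduction, and an analytic covering $p:E\to\mathsf A$ with kernel a lattice $\bZ^s$. The map $-\log|\cdot|$ on the torus extends to a homomorphism $\val:E\to\bR^s$, and $\val(n)=Yn$ for $n\in\bZ^s$, with $Y$ symmetric and positive definite. We put
$$\beta=Y^{-1}\val ,$$
which is defined modulo $\bZ^s$ on $\mathsf A$. We have $p^*\cL=q^*\cM$ for the corresponding bundle $\cM$ on $\mathsf B$. In terms of the model metric on $\cM$, the canonical metric at $x\in E$ is
\begin{equation}\label{metric}
\|\cdot\|=\|\cdot\|_{\cM}\ \exp\big(-2\,Y^{-1}[\val x]\big).
\end{equation}

A section $F$ of $\cL^D$ has a Fourier expansion $p^*F=\sum_{m\in\bZ^s}F_m$ along the torus. The term $F_m$ is given by a section $f_m$ of a twist of $\cM^D$ by an algebraically trivial bundle on $\mathsf B$. Completing the square in \eqref{metric} gives
\begin{equation}\label{fourier}
\|F_m(x)\|=\varphi_m(q(x))\,\exp\big(-2D\,Y[\beta(x)+m/4D]\big),
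\end{equation}
where $\varphi_m$ is a constant multiple of the model norm of $f_m$. The $f_m$ may be prescribed arbitrarily for $m$ in a set of representatives of $\bZ^s/4D\bZ^s$, each in a space of dimension $(4D)^{g-s}$. The others are determined by periodicity, and
\begin{equation}\label{periodic}
\varphi_{m+4Dn}(b)=\varphi_m(b+q(n)),\qquad \sup_{\mathsf A}\|F\|=\max_m\,\sup_{\mathsf B}\varphi_m .
\end{equation}

We also need the uniformization in families, near a point $\gamma\in B\setminus B^\circ$. Let $r=\dim T_\gamma$, let $v$ be a place of $K$, let $z$ be a coordinate at $\gamma$, and put $y=-\log|z|_v$. All of the following statements hold on a sufficiently small $v$-adic disk around $\gamma$.

\medskip\noindent{\em Archimedean places.} In a suitable symplectic basis, $A_t=\bC^g/(\bZ^g+\tau(t)\bZ^g)$, with
$$\tau(t)=\frac{\log z}{2\pi i}\,Q+\tau_0(z),\qquad Q=\begin{pmatrix}Q'&0\\0&0\end{pmatrix}.$$
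Here $Q'$ is a positive definite integral $r\times r$ matrix, $\tau_0$ is holomorphic at $0$, and the lower right block of $\tau_0(0)$ is a period matrix of $A_\gamma$. The exponential map to $\cG$ is defined over the whole disk, and $T_\gamma$ is the image of $\bC^r\times\{0\}$. We put
$$Y_t=2\pi\Im\tau(t)=yQ+2\pi\Im\tau_0(z),\qquad \val\zeta=2\pi\Im\zeta,\qquad \beta=Y_t^{-1}\val .$$
Then $\beta$ is defined modulo $\bZ^g$ on $A_t$, and \eqref{metric} holds with $\cM$ the trivial bundle. This is the usual norm of a theta function.

\medskip\noindent{\em Non-archimedean places.} Use whichever of the levels $3$ and $4$ is invertible at $v$. A small disk around $\gamma$ maps into a single residue class of a toroidal compactification of the moduli space. Thus, after rescaling $z$, the scheme $\cG$ extends to a semiabelian scheme over $\cO_v[[z]]$. By the theory of degenerations \cite[Chapters II--IV]{FC}, \cite{BL}, after a finite extension of $K_v$, the groups $E$ and $\mathsf B$ and the bundle $\cM$ for the fibers $A_t$ are the specializations of objects over $\cO_v[[z]]$. The map $p$ is an \'etale analytic surjection onto $\cG$ over the whole disk, the identity $p^*\cL=q^*\cM$ holds there, and
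$$Y_t=Y_0+yQ .$$
Both $s\times s$ matrices are positive semidefinite, $Y_0$ is a real multiple of an integral matrix, and $Q$ is integral of rank $r$. At $z=0$ the period lattice is $\bZ^s\cap\ker Q$, and $p$ identifies $T_\gamma$ with the subtorus of $\mathbb G_m^s$ whose cocharacters span the image of $Q$.

\medskip
In both cases a section $P\in\Lambda$ lifts to the covering space near $z=0$, through any chosen lift of $P_\gamma$. We write $w_P(t)$ for the image of the lift under $\val$. It is harmonic if $v$ is archimedean, and constant near $\gamma$ otherwise. By \eqref{metric}, the function
\begin{equation}\label{potential}
u_P(t)=2\,Y_t^{-1}[w_P(t)]
\end{equation}
is a local potential for the metric on $P^*\cL$. At a non-archimedean place, this uses the fact that the image of the lift in $\mathsf B$ stays in one residue class.

\subsection{The adelic metric}
The following extends \cite[Theorem 1.1]{DM1} to higher dimension, apart from the vanishing of the self-intersection. It is essentially known \cite{Gr,Ca}. We include a proof because we need the height at the singular fibers.

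\begin{proposition}\label{adelic}
For $P\in\Lambda$, the canonical metrics make $L_P=P^*\cL$ into a continuous, semipositive, adelically metrized line bundle $\Lb_P$ on $B$ of degree $\hh_A(P)$. Its height function $h_P$ equals $\hh_t(P_t)$ at $t\in B^\circ$. At $\gamma\notin B^\circ$, it equals the N\'eron--Tate height of the image of $P_\gamma$ in $A_\gamma$.
\end{proposition}

\begin{proof}
The data $\cG$, $\cL$, $P$ and the isomorphism $[2]^*\cL=\cL^4$ spread out over all but finitely many places of $K$. At those places the model metric on the integral points of $\cG$ is compatible with $[2]$, so it is the canonical metric. Hence the metric is adelic. The same argument at the places of $B$ gives the degree.

Over $B^\circ$, Tate's telescoping series exhibits the metric as a locally uniform limit of semipositive metrics. Near $\gamma$, the quadratic form $Y_t^{-1}$ converges as $y\to\infty$. Its limit is obtained by restricting a linear form $w$ to $\ker Q$ and applying the dual of the form $\lim Y_t|_{\ker Q}$. So \eqref{potential} extends continuously to $\gamma$, and the extension is subharmonic. This implies semipositivity \cite{Th}, as in \cite[\S4.1]{DM1}. Finally, the limit of \eqref{metric} is the same formula for the quotient $A_\gamma$. This identifies the height at $\gamma$.
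\end{proof}

Since its height is non-negative, $\Lb_P$ is nef. We use two standard facts from \cite{Z1}: for nonzero $P,P'\in\Lambda$,
\begin{equation}\label{zhang}
\Lb_P\cdot\Lb_{P'}\geq0,\qquad \frac{\Lb_P\cdot\Lb_P}{2\deg L_P}\leq\liminf_{n\to\infty} h_P(t_n)
\end{equation}
for every sequence of distinct points $t_n$.

The map $P\mapsto\Lb_P$ is quadratic. So for $X\in\Lambda_\bR$ we may define $\Lb_X$ as a real linear combination of finitely many $\Lb_P$. Its height function $h_X$ on $B(\Kbar)$ and its curvature measures $\mu_{X,v}$ on the analytic curves $B_v^{an}$ are quadratic in $X$. They are non-negative, by continuity from the rational points. The measures give no mass to classical points, because their potentials are continuous.

For a continuous integrable adelic line bundle $\overline M$ on $B$ and a nonzero rational section $\Delta$ of $M$, we have \cite[Th\'eor\`eme 1.4]{CLT}
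\begin{equation}\label{product}
\Lb_X\cdot\overline M=\sum_{b\in B(\Kbar)}h_X(b)\,\ord_b\Delta\ -\ \sum_v n_v\int_{B_v^{an}}\log\|\Delta\|_v\,d\mu_{X,v},
\end{equation}
where $n_v=[K_v:\bQ_v]/[K:\bQ]$. The integrals converge absolutely. Both sides are linear in $\Lb_X$, so the formula is valid for real $X$.

We call $X$ {\em small} if $\|X\|=1$ and $h_X(t_n)\to0$ along some sequence of distinct points.

\begin{lemma}\label{radical}
If $X$ is small, there is a constant $C$ such that
$$0\leq\Lb_X\cdot\Lb_P\leq C\,\dist(P,\bR X)^2\qquad\text{for all }P\in\Lambda_\bR .$$
\end{lemma}

\begin{proof}
By \eqref{limit}, the points $t_n$ have bounded height. So the quadratic forms $P\mapsto h_P(t_n)$ are uniformly bounded, and $\limsup h_P(t_n)\leq C\|P-X\|^2$. Apply \eqref{zhang} to points $P\in\Lambda\otimes\bQ$ tending to $X$. This gives $\Lb_X\cdot\Lb_X=0$. The quadratic form $P\mapsto\Lb_X\cdot\Lb_P$ is positive semidefinite and vanishes at $X$, so it descends to $\Lambda_\bR/\bR X$.
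\end{proof}

\subsection{The measures near a singular fiber}\label{measures}
Fix $\gamma\notin B^\circ$, and put
$$\Lambda^T=\{P\in\Lambda: P_\gamma\in T_\gamma\}.$$
For a basis of $\Lambda^T$, choose lifts whose values at $z=0$ lie in $\bC^r\times\{0\}$ or in the subtorus described in \S\ref{unif}. Extend $w_P$ linearly to $\Lambda^T_\bR=\Lambda^T\otimes\bR$. Then $w_X(\gamma)$ lies in the image of $Q$. It is the image of $\spe_\gamma(X)\in T_\gamma(K)\otimes\bR$ under $-\log|\cdot|_v$.

\begin{lemma}\label{mass}
Let $X\in\Lambda^T_\bR$, and suppose that $w_X(\gamma)\neq0$ at the place $v$.
\begin{enumerate}
\item Every open disk around $\gamma$ has positive $\mu_{X,v}$-measure.
\item If $v$ is archimedean, there is a $c>0$ such that $\mu_{X,v}\{y_1<y<2y_1\}\geq c/y_1^2$ for all large $y_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The potential $u_X$ of \eqref{potential} is positive on a small punctured disk and vanishes at $\gamma$. By the minimum principle it is not harmonic on any disk around $\gamma$, which proves (1). In the archimedean case,
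$$u_X=\alpha/y+O(y^{-2})\quad\text{with }\alpha>0 .$$
The mean of $u_X$ over the circle $|z|=e^{-y}$ is a convex function of $y$, and minus its derivative is the mass of the disk $|z|<e^{-y}$. By convexity this mass is asymptotic to $\alpha/y^2$, which proves (2).
\end{proof}

\section{A determinant inequality}

In this section $X$ is a small point and $e\geq1$ is a fixed integer. By a {\em place} $\fp$ we mean either a point $b\in B(\Kbar)$, with the absolute value $\exp(-\ord_b)$ on $k$, or a pair $(v,t)$ with $t\in B^\circ(\bC_v)$. Each place gives an abelian variety over a complete, algebraically closed field. A {\em region} $\Omega$ is either a single place $b$, or an open subset of some $B_v^{an}$. Its {\em weight} is
$$\omega(\Omega)=h_X(b)\qquad\text{or}\qquad\omega(\Omega)=n_v\,\mu_{X,v}(\Omega),$$
respectively. We regard the right side of \eqref{product} as the integral of $-\log\|\Delta\|$ against this positive measure. An inequality between continuous functions at classical points extends to the Berkovich space by density. Finitely many values of $t$ may always be ignored in the places $(v,t)$.

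\subsection{Sections of small norm}

\begin{lemma}\label{basis}
There are an infinite sequence $\cD=\{D_1<D_2<\cdots\}$ of integers with $D_{j+1}\leq5D_j$, and a non-negative integrable function $c(\fp)$, with the following property. For $D\in\cD$, the $k$-vector space $H^0(A^e,\cL^D)$ is spanned by sections $F$ satisfying
$$\log\sup\|F\|_\fp\leq c(\fp)\log D\quad\text{at every place }\fp .$$
\end{lemma}

\begin{proof}
Let $(x_i)$ be a basis of $H^0(A^e,\cL)$. We have $[2]^*x_j=\Phi_j(x)$ for forms $\Phi_j$ of degree $4$ with no common zero on $A^e$. The Nullstellensatz gives an inequality
$$\log\max_j|\Phi_j(x)|_\fp\geq4\log\max_i|x_i|_\fp-c_0(\fp)$$
on $A^e$. Here $c_0$ is a finite sum of functions $\log^+|f|_\fp$ with $f\in k$, plus a constant at the archimedean places. Such a function is integrable. Telescoping gives $\log\sup\|x_i\|_\fp\leq c_0(\fp)/3$. Every section of a power of $\cL$ is a polynomial in the $x_i$, so any one such section satisfies a bound of the same form.

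Apply Castelnuovo--Mumford regularity to the sheaf $[2]_*\cO$. This shows that, for a large integer $a$ divisible by $4$, the multiplication map
$$H^0(\cL^a)\otimes[2]^*H^0(\cL^b)\to H^0(\cL^{a+4b})$$
is surjective for all $b\geq0$. Put $D_1=a$ and $D_{j+1}=a+4D_j$. Then $H^0(\cL^{D_j})$ is spanned by the products $\prod_{i<j}[2^i]^*s_i$, with each $s_i$ in a fixed basis of $H^0(\cL^a)$. Pulling back by $[2]$ preserves sup norms for the canonical metric, and $j=O(\log D_j)$.
\end{proof}

\subsection{The inequality}
Let $H\subset A^e$ be a nonzero abelian subvariety. We write $V(H,D)$ for the image of $H^0(A^e,\cL^D)$ in $H^0(H,\cL^D)$, and use the same notation at each place. A finite set $\Sigma\subset H(k)$ is {\em $D$-dense} in $H$ if no nonzero element of $V(H,D)$ vanishes on it.

\begin{proposition}\label{key}
There is a constant $C$, depending only on $A$, $X$ and $e$, with the following property. Let $D\in\cD$, and let $\Sigma\subset\Lambda^e\cap H(k)$ be $D$-dense in $H$. Let $\Omega$ be a region, and let $\vartheta,\eta>0$. Suppose that at each place of $\Omega$ there is a subspace $W\subset V(H,D)$ with $\dim W\geq\vartheta\dim V(H,D)$ and
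\begin{equation}\label{smallW}
\max_{x\in\Sigma}\|F(x)\|\leq \exp(-\eta D)\,\sup_H\|F\|\qquad\text{for all }F\in W .
\end{equation}
Then
$$\omega(\Omega)\,\vartheta\,\eta\ \leq\ C\max_{\bP\in\Sigma}\dist\big(\bP,(\bR X)^e\big)^2+C\,\frac{\log D}{D}.$$
\end{proposition}

\begin{proof}
Put $M=\dim V(H,D)\leq(4D)^{eg}$. Choose a basis $F_1,\ldots,F_M$ among the restrictions of the sections in Lemma \ref{basis}. By density there are $\bP_1,\ldots,\bP_M\in\Sigma$ with
$$\Delta=\det\big(F_i(\bP_j)\big)\neq0 .$$
This is a rational section of $\bigotimes_j\bP_j^*\cL^D$, which is a tensor product of the bundles $L_P^D$ for the coordinates $P$ of the points $\bP_j$.

We bound $\|\Delta\|_\fp$. Give $V(H,D)$ the sup norm on $H$. Evaluation at $\bP_1,\ldots,\bP_M$ is a linear map of norm at most $1$ to a direct sum of $M$ normed lines, with the maximum norm. If $\fp\in\Omega$, its restriction to $W$ has norm at most $\exp(-\eta D)$. At a non-archimedean place, compute its determinant in an almost orthogonal basis which contains a basis of $W$. At an archimedean place, do the same after replacing both norms by Hermitian norms, which costs a factor of at most $\sqrt M$ for each. We get
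$$\log\|\Delta\|_\fp\leq M\,c(\fp)\log D+\epsilon_\fp\,M\log M-\mathbf 1_\Omega(\fp)\,\vartheta\eta MD,$$
where $\epsilon_\fp$ is $1$ at the archimedean places and $0$ elsewhere. Inserting this in \eqref{product} gives
$$D\sum_{j=1}^M\ \sum_{P\text{ a coordinate of }\bP_j}\Lb_X\cdot\Lb_P\ \geq\ \omega(\Omega)\,\vartheta\eta MD-CM\log D .$$
Divide by $MD$ and apply Lemma \ref{radical}.
\end{proof}

\subsection{Dense sets of multiples}
Degrees are taken with respect to $\cL$. We use the following case of Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph}. Let $n=\dim H$, and let $\Sigma_0\subset H$ be a finite set containing $0$. If a nonzero section of $\cL^D$ on $H$ vanishes on the $n$-fold sum $\Sigma_0+\cdots+\Sigma_0$, then there is an abelian subvariety $H'\subsetneq H$ with
$$\#\big((\Sigma_0+H')/H'\big)\,\deg H'\leq(2D)^n\deg H .$$

\begin{lemma}\label{zero}
Let $\bP\in H(k)$ and $J=(2D)^n\deg H$. Suppose that no abelian subvariety $H'\subsetneq H$ of degree at most $J$ contains a point $j\bP$ with $j\neq0$. Then $\{j\bP:0\leq j\leq nJ\}$ is $D$-dense in $H$.
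\end{lemma}

\begin{proof}
Otherwise, apply the estimate to $\Sigma_0=\{j\bP:0\leq j\leq J\}$. The subvariety $H'$ has degree at most $J$, and two of these $J+1$ multiples are congruent modulo $H'$.
\end{proof}

The following consequence is enough for the non-archimedean places.

\begin{cor}\label{qualitative}
Let $\Lambda'\subset\Lambda$ be a subgroup with $X\in\Lambda'\otimes\bR$. Let $\Omega$ be a region and $\vartheta,\eta>0$. Suppose that, for all large $D$ and at each place of $\Omega$, there is a subspace $W\subset H^0(A,\cL^D)$ of dimension at least $\vartheta(4D)^g$ with $\|F(P)\|\leq \exp(-\eta D)\sup\|F\|$ for all $F\in W$ and $P\in\Lambda'$. Then $\omega(\Omega)=0$.
\end{cor}

\begin{proof}
Take $e=1$ and $H=A$, and fix a large $D\in\cD$. By Dirichlet's theorem there are nonzero $P\in\Lambda'$ arbitrarily close to $\bR X$. Since $A$ is simple, Lemma \ref{zero} applies to each of them, with the same $J$. Proposition \ref{key} then gives $\omega(\Omega)\vartheta\eta\leq C(\log D)/D$. Let $D\to\infty$.
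\end{proof}

\section{Local estimates for theta functions}

We now construct the subspaces $W$. In each case the given points avoid a part of the abelian variety, and $W$ consists of sections concentrated there.

\subsection{Non-archimedean places}
We use the notation of \S\ref{unif}. By a polydisk of radius $\theta<1$ in $\mathsf B$, we mean a translate of the closed polydisk of that radius in the formal group.

\begin{lemma}\label{nonarch}
Let $\Sigma$ be a set of points of $\mathsf A$. In each of the following cases, there is a subspace $W\subset H^0(\mathsf A,\cL^D)$ of dimension at least $(4D)^g/3$ with $\|F(x)\|\leq \exp(-\eta D)\sup\|F\|$ for all $F\in W$ and $x\in\Sigma$.
\begin{enumerate}
\item There is a nonzero $\xi\in\bZ^s$ with $\xi\cdot\beta(x)\in\bZ$ for all $x\in\Sigma$. Here $D$ exceeds the entries of $\xi$ in absolute value, and $\eta=1/(8\,Y^{-1}[\xi])$.
\item We have $s<g$, and $q(p^{-1}\Sigma)$ is covered by $\nu$ polydisks of radius $\theta<1$. Here $D\geq\nu$ and $\eta=\log(1/\theta)/\nu$.
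\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $W$ consist of the sections with $F_m=0$ whenever $\dist(\xi\cdot m/4D,\bZ)<1/4$. The map $m\mapsto\xi\cdot m/4D$ has as its image a nontrivial finite subgroup of $\bR/\bZ$. At least a third of the elements of such a subgroup are at distance at least $1/4$ from $0$, which gives the dimension. For the remaining $m$ and for $x\in p^{-1}\Sigma$, the Cauchy--Schwarz inequality gives
$$Y^{-1}[\xi]\cdot Y[\beta(x)+m/4D]\geq\big(\xi\cdot(\beta(x)+m/4D)\big)^2\geq1/16 .$$
Now apply \eqref{fourier} and \eqref{periodic}.

(2) Let $T=\lfloor2D/\nu\rfloor\geq D/\nu$. For $m$ in a set of representatives modulo $4D$, require $f_m$ to vanish to order $T$ at the center of each polydisk. This imposes at most $\nu T^{g-s}\leq(4D)^{g-s}/2$ conditions on each $f_m$. By the Schwarz lemma, $\varphi_m\leq\theta^T\sup\varphi_m$ on $q(p^{-1}\Sigma)$. That set is stable under translation by $q(\bZ^s)$, so by \eqref{periodic} the inequality holds for all $m\in\bZ^s$. Apply \eqref{fourier} again.
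\end{proof}

\subsection{Archimedean places}
Let $\mathsf A$ be a complex abelian variety of dimension $N$ with an ample bundle $\cL$. Give $\Lie\mathsf A$ the Hermitian norm for which $|\zeta|^2$ is a potential for the canonical metric, and give $\mathsf A$ the induced distance.

\begin{lemma}\label{arch}
There is a constant $C_N$ with the following property. Suppose that every nonzero period has length at least $2\rho$, and that $D\rho^2\geq C_N$. Let $H\subset\mathsf A$ be an abelian subvariety of dimension $n$, and let $x_0\in H$. There is a subspace $W\subset V(H,D)$ with $\dim W\geq(D\rho^2/2)^n/n!$ such that
$$\|F(x)\|\leq \exp(-D\rho^2/5)\,\sup_H\|F\|$$
for all $F\in W$ and all $x\in H$ at distance at least $\rho$ from $x_0$ in $\mathsf A$.
\end{lemma}

\begin{proof}
Put the origin of the universal cover over $x_0$, and trivialize $\cL^D$ there so that the section $1$ has norm $\exp(-D|\zeta|^2)$. Let $f$ be a polynomial of degree at most $T=\lfloor D\rho^2/2\rfloor$ on $\Lie H$, extended to $\Lie\mathsf A$ by orthogonal projection. Let $F$ be the Poincar\'e series obtained by summing the translates of $f$ under the period lattice. The translate by a period $\sigma$ has norm $|f(\zeta+\sigma)|\exp(-D|\zeta+\sigma|^2)$.

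Normalize $f\neq0$ so that its maximum modulus on $|\zeta|\leq\rho/2$ is $1$. For $|\zeta|\geq\rho$, the maximum principle gives $|f(\zeta)|\leq(2|\zeta|/\rho)^T\leq\exp(D|\zeta|^2/2)$. A coset of the lattice has at most $(j+2)^{2N}$ points of length less than $(j+1)\rho$. So the terms with $|\zeta+\sigma|\geq\rho$ have total norm at most
$$\sum_{j\geq1}(j+2)^{2N}\exp(-D\rho^2j^2/2)\leq C_N'\exp(-D\rho^2/2).$$
This bounds $\|F(x)\|$ at distance at least $\rho$ from $x_0$. On the other hand, there is a point of $\Lie H$ with $|\zeta|\leq\rho/2$ and $|f(\zeta)|=1$. There the term $\sigma=0$ has norm at least $\exp(-D\rho^2/4)$, and all other terms are covered by the bound above. Hence $\sup_H\|F\|\geq\frac12\exp(-D\rho^2/4)$ when $D\rho^2$ is large. This proves the estimate, and shows that $f\mapsto F|_H$ is injective. The image $W$ has dimension $\binom{T+n}{n}\geq(T+1)^n/n!$.
\end{proof}

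\section{Proofs of Theorems \ref{main} and \ref{real}}

We begin with Theorem \ref{real}. Suppose that $X$ is small, that $\gamma$ is partially degenerate, and that $\spe_\gamma(X)\neq0$. Put $r=\dim T_\gamma$, so that $0<r<g$. We derive a contradiction in three steps.

\subsection{The abelian part}\label{step1}
Consider the place $b=\gamma$ of $k$. There $A$ has toric rank $r\geq1$. Every point of $\Lambda$ reduces to the identity component, so it has $\beta=0$ modulo $\bZ^r$. Lemma \ref{nonarch}(1) applies with $\Sigma=\Lambda$ and $\xi$ the first basis vector. Corollary \ref{qualitative} gives $h_X(\gamma)=0$.

By Proposition \ref{adelic} and the positive definiteness of the N\'eron--Tate height, the image of $X$ in $A_\gamma(K)\otimes\bR$ is zero. Thus $X\in\Lambda^T_\bR$, and $\spe_\gamma(X)$ is a nonzero element of $T_\gamma(K)\otimes\bR$. By the $S$-unit theorem, the logarithmic map $K^*\otimes\bR\to\bigoplus_v\bR$ is injective. So there is a place $v$ of $K$ at which
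$$w_X(\gamma)\neq0 .$$
We fix this place, and the lifts of the sections in $\Lambda^T$ chosen in \S\ref{measures}.

\subsection{The case of a non-archimedean place}\label{step2}
Let $\Omega$ be a small open disk around $\gamma$ in $B_v^{an}$. It has positive weight, by Lemma \ref{mass}. Let $s\geq r$ be the toric rank at $v$ of the fibers $A_t$ for $t\in\Omega\setminus\{\gamma\}$.

Suppose first that $s>r$. Choose a nonzero $n\in\bZ^s\cap\ker Q$. The vector $Y_tn=Y_0n$ is nonzero and independent of $t$, and it is proportional to an integral vector $\xi$. For $P\in\Lambda^T$, the constant $w_P$ lies in the image of $Q$, so that
$$(Y_0n)\cdot Y_t^{-1}w_P=n\cdot w_P=0 .$$
Thus $\xi\cdot\beta(P_t)\in\bZ$. Since $Y_t^{-1}[\xi]$ is bounded on $\Omega$, Lemma \ref{nonarch}(1) applies with a value of $\eta$ independent of $t$.

Suppose next that $s=r$, so that $s<g$. Let $\Gamma_t\subset\mathsf B_t$ be the group generated by the images of the periods and of the lifts of $\Lambda^T$. It has a finite set of generators which are analytic in $z$ near $0$. For the periods, this is because their images are sections of $\mathsf B$ over $\cO_v[[z]]$. At $z=0$ the generators reduce to points over a finite field, so there is an integer $N\geq1$ which multiplies them into the formal group. After shrinking $\Omega$, continuity gives a $\theta<1$ such that these multiples lie in the polydisk of radius $\theta$ about the origin, for all $t\in\Omega$. This polydisk is a subgroup. So $\Gamma_t$ is covered by a number of its translates which is bounded independently of $t$. Lemma \ref{nonarch}(2) applies, again with $\eta$ independent of $t$.

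In both cases, Corollary \ref{qualitative} with $\Lambda'=\Lambda^T$ gives $\omega(\Omega)=0$, a contradiction.

\subsection{The case of an archimedean place}\label{step3}
Here we use Proposition \ref{key} with $e=g$.

\medskip\noindent{\em A real linear relation.} Let $j>r$. The $j$-th row of $Y_t$ has no logarithmic term, so it equals $a^{(j)}+O(|z|)$ for a constant vector $a^{(j)}\in\bR^g$. The matrix $Y_t^{-1}$ is bounded near $\gamma$. Hence, for any holomorphic map $\ell$ from the disk to $\bC^g$,
\begin{equation}\label{relation}
a^{(j)}\cdot\beta(\ell(z))=2\pi\Im\ell_j(0)+O(|z|).
\end{equation}
For $P\in\Lambda_\bR^T$ put $\beta(P,t)=Y_t^{-1}w_P(t)\in\bR^g$. This is linear in $P$, and it is $O(\|P\|)$ uniformly in $t$. By \eqref{relation} and our choice of lifts,
\begin{equation}\label{relationX}
a^{(j)}\cdot\beta(X,t)=O(|z|).
\end{equation}

Define a character of the real torus $A_t^g$ by
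$$\Xi(x_1,\ldots,x_g)=\beta_1(x_1)+\cdots+\beta_g(x_g)\in\bR/\bZ .$$
It is given by a locally constant integral cohomology class. So whether it vanishes on the fiber $H_t$ of an abelian subvariety $H\subset A^g$ does not depend on $t$. Let $H_\Xi$ be the largest abelian subvariety on which it vanishes. For $a\in\bR^g$, write $a\otimes X=(a_1X,\ldots,a_gX)$.

\begin{lemma}\label{choice}
For some $j>r$, the point $a^{(j)}\otimes X$ does not lie in $H_\Xi(k)\otimes\bR$.
\end{lemma}

\begin{proof}
The algebra $\End(A)\otimes\bR$ is semisimple. So the annihilator of $X$ is the left ideal generated by $1-\varepsilon$, for some nonzero idempotent $\varepsilon$. Let $\psi=(\psi_{hi})$ be an endomorphism of $A^g$ whose kernel has identity component $H_\Xi$. Suppose that $\psi(a\otimes X)=0$. Each element $\sum_ia_i\psi_{hi}$ annihilates $X$, so its product with $\varepsilon$ is zero. Thus $a\otimes\varepsilon\zeta$ lies in $\Lie H_{\Xi,t}$ for all $\zeta\in\Lie A_t$, and consequently $a\cdot\beta(\varepsilon\zeta)=0$.

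Suppose this happens for all the vectors $a=a^{(j)}$ with $j>r$. Since $\varepsilon$ acts holomorphically and $\bC$-linearly on $\Lie\cG$, we may apply \eqref{relation} to $\varepsilon\zeta$ and $i\varepsilon\zeta$ for constant $\zeta$. It follows that $\varepsilon$ maps $\Lie G_\gamma$ into $\Lie T_\gamma$, so it acts as zero on $\Lie A_\gamma(\bC)=H_1(A_\gamma(\bC),\bR)$. But $\End(A)\otimes\bQ$ is a division algebra and $A_\gamma\neq0$. So it acts faithfully on $H_1(A_\gamma(\bC),\bQ)$, and the action remains faithful after tensoring with $\bR$. This contradicts $\varepsilon\neq0$.
\end{proof}

Fix such a $j$, and put $\bX=a^{(j)}\otimes X$. In particular $\bX\neq0$. For an abelian subvariety $H\subset A^g$, let $d(\cdot,H)$ denote the distance in $\Lambda_\bR^g$ to $H(k)\otimes\bR$.

\medskip\noindent{\em Choice of a subvariety.} We have no Diophantine information about $\bX$, so we must allow for very good approximations by subgroups. Call an integer $n$ {\em admissible} if, for every $\kappa>0$, there is an abelian subvariety $H\subset A^g$ of dimension $n$ with $d(\bX,H)\leq(2\deg H)^{-\kappa}$. The integer $g^2$ is admissible and $0$ is not. Let $n$ be the least admissible integer. There is then a $\kappa_0$ such that
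\begin{equation}\label{dioph}
d(\bX,H')>(2\deg H')^{-\kappa_0}\qquad\text{whenever }\dim H'<n .
\end{equation}
Let $\kappa$ be large. Choose $H$ of dimension $n$ for the exponent $\kappa^2$, and put $Z=(2\deg H)^\kappa$. Then
$$Z\geq2^\kappa,\qquad \deg H\leq Z,\qquad d(\bX,H)\leq Z^{-\kappa}.$$
From now on all constants are independent of $\kappa$, and we will let $\kappa\to\infty$. Since $d(\bX,H_\Xi)>0$, we have $H\not\subset H_\Xi$ for large $\kappa$. Thus $\Xi$ is nontrivial on $H_t$.

\medskip\noindent{\em Choice of the points.} Choose $D\in\cD$ with $Z^2\leq D\leq5Z^2$, and put $J=(2D)^n\deg H$. This is at most a fixed power of $Z$. Let $m_0$ be the order of the torsion subgroup of $A(k)$. There is a constant $c_1$ such that $\delta=Z^{-c_1}$ satisfies
\begin{equation}\label{delta}
\delta\leq(2J)^{-\kappa_0},\qquad nJ\,m_0Z\,\delta\leq Z^{-1}.
\end{equation}
By Dirichlet's theorem there are a constant $c_2$, an integer $N$ with $1\leq N\leq Z^{c_2}$, and a point $\bP_0\in(\Lambda^T)^g$ such that
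$$\|\bP_0-N\bX\|\leq\delta .$$
If $\kappa\geq c_1+c_2$, then $d(\bP_0,H)\leq2\delta$.

The symmetric idempotent of $\End(A^g)\otimes\bQ$ with image $H$ has the form $N_H/m_H$, where $N_H$ is an endomorphism with image $H$ and $m_H\leq\deg H$ is the exponent of the induced polarization on $H$; see \cite[\S5.3]{BiL}. It acts on $\Lambda_\bR^g$ as the orthogonal projection to $H(k)\otimes\bR$. So the point $m_H\bP_0-N_H\bP_0$ of $A^g(k)$ has norm at most $2Z\delta\leq2/Z$. For large $Z$ it must be torsion. Hence
$$\bP=m_0m_H\bP_0\in(\Lambda^T)^g\cap H(k).$$
If a nonzero integer multiple of $\bP$ lay in some $H'\subsetneq H$ of degree at most $J$, we would have $d(\bX,H')\leq\delta/N\leq\delta$. This is excluded by \eqref{dioph} and \eqref{delta}. By Lemma \ref{zero}, the set
$$\Sigma=\{i\bP:0\leq i\leq nJ\}$$
is $D$-dense in $H$. By \eqref{delta}, each of its points is within $1/Z$ of the line $\bR\bX\subset(\bR X)^g$.

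\medskip\noindent{\em Choice of the region.} Put $y_1=(c_1+c_2)\log Z$, and let $\Omega$ be the annulus $y_1<y<2y_1$. By Lemma \ref{mass},
$$\omega(\Omega)\geq c\,(\log Z)^{-2}.$$
For $t\in\Omega$ we have $N|z|\leq\delta$. So \eqref{relationX} gives
$$\Xi(\bP_{0,t})\equiv N\,a^{(j)}\cdot\beta(X,t)+O(\delta)=O(\delta)\pmod\bZ .$$
By \eqref{delta}, it follows that $\Xi=O(1/Z)$ on $\Sigma_t$. Choose $x_0\in H_t$ with $\Xi(x_0)=1/2$.

On each factor of $A_t^g$, the Hermitian form of Lemma \ref{arch} is $4\pi^2Y_t^{-1}$. Near $\gamma$, the eigenvalues of $Y_t$ lie between $c$ and $Cy$. It follows that $\Xi$ is Lipschitz with a constant independent of $t$, and that every nonzero period has squared length at least $c/y$. So there is a constant $c_3>0$ such that, with $\rho^2=c_3/\log Z$, the periods have length at least $2\rho$ and $\Sigma_t$ has distance at least $\rho$ from $x_0$. Moreover $D\rho^2\to\infty$. We have $\dim V(H,D)\leq D^n\deg H/n!$, so Lemma \ref{arch} provides the subspaces required in \eqref{smallW}, with
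$$\vartheta=(\rho^2/2)^n/Z,\qquad \eta=\rho^2/5 .$$
Proposition \ref{key} now reads
$$\frac{c}{Z\,(\log Z)^{n+3}}\ \leq\ \frac{C}{Z^2}+\frac{C\log Z}{Z^2},$$
which is false for large $Z$. This completes the proof of Theorem \ref{real}. \qed

\subsection{From real points to the regulator}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U\subset\Lambda_\bR$ be the real span of $P_1,\ldots,P_m$. The product of the maps $\spe_\gamma$, over the partially degenerate $\gamma$, is defined over $\bQ$. By hypothesis the images of the $P_i$ are independent over $\bQ$. So the $P_i$ form a basis of $U$, and this product is injective on $U$.

Suppose the first assertion fails. Then there are distinct points $t_n$ and unit vectors $X_n\in U$ with
$$h_{X_n}(t_n)/\max\{1,h(t_n)\}\to0 .$$
By \eqref{limit}, the quadratic forms $X\mapsto h_X(t)/h(t)$ converge to $\|X\|^2$ as $h(t)\to\infty$. So the heights $h(t_n)$ are bounded, and therefore so are the forms $X\mapsto h_X(t_n)$. Pass to a subsequence along which $X_n\to X$. Then $h_X(t_n)\to0$. By Theorem \ref{real}, the unit vector $X\in U$ is killed by $\spe_\gamma$ for all partially degenerate $\gamma$, a contradiction.

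By homogeneity and continuity the inequality holds for real $n_i$. So, outside the finite exceptional set, all eigenvalues of the matrix $(\langle P_{i,t},P_{j,t}\rangle_t)$ are at least $c$. This gives $R(t)\geq c^m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ZP}]
If $\sum n_ix_i=0$, the Cauchy--Schwarz inequality gives
$$\hh_t\Big(\sum n_iP_{i,t}\Big)=\hh_t\Big(\sum n_iy_i\Big)\leq\Big(\sum n_i^2\Big)\sum\hh_t(y_i).$$
So the constant $c$ of Theorem \ref{main} has the required property.
\end{proof}

\begin{remark}\label{limits}
The argument of \S\ref{step1} needs only $r\geq1$. For $g=1$ its conclusion, the vanishing of the height at the singular fibers, agrees with the computation in \cite[\S4.2]{DM1}. The inequality $r<g$ is used in \S\ref{step2} and \S\ref{step3}. If $r=g$, the curve $y\mapsto(Y_0+yQ)^{-1}w$ may span $\bR^g$, and there need not be any relation like \eqref{relationX}. The hypothesis $\spe_\gamma(X)\neq0$ is what makes the weight near $\gamma$ large. Without it, the archimedean mass of the disk $|z|<\varepsilon$ is at most a power of $\varepsilon$.
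\end{remark}

\section{The hypothesis, illustrated}\label{examples}

\subsection{A family of genus two}
The basic example in \cite{DM1} is the Legendre family, with sections of constant $x$-coordinate. Its analogue in genus $2$ is
$$C_t:\quad y^2=x(x-1)(x-2)(x-3)(x-t).$$
The monodromy of this family is Zariski dense in $\mathrm{Sp}_4$ (see \cite[\S10.1]{KS}), so the generic Jacobian is geometrically simple. For $a\in\bQ\setminus\{0,1,2,3\}$, let $P_a$ be the class of $(a,y)-\infty$, which is a section after a quadratic base change. Put $d(a)=(a-1)(a-2)(a-3)$.

\begin{proposition}
If $d(a_1),\ldots,d(a_m)$ are distinct in $\bQ^*/\bQ^{*2}$, then $P_{a_1},\ldots,P_{a_m}$ are independent at the boundary.
\end{proposition}

\begin{proof}
The curve $C_0$ has one node, and its normalization is the elliptic curve $y^2=u^3-u$, with $u=x-2$. So $t=0$ is partially degenerate. The image of $P_a$ on this elliptic curve is $(a-2,\pm\sqrt{d(a)})$. It corresponds to a rational point on the quadratic twist by $d(a)$, which is not of order $2$. The twists of this curve are the congruent number curves, whose only rational torsion is their $2$-torsion. So the images of the $P_{a_i}$ have infinite order. The Galois group of $\bQ$ acts on them by distinct characters, so they are independent.
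\end{proof}

For instance, Theorem \ref{main} applies to $P_4,P_6,P_7,P_8$. It also applies to groups of sections of arbitrarily large rank.

\subsection{Pencils of plane curves}

\begin{proof}[Proof of Corollary \ref{pencils}]
For $F_1$ outside a proper closed subset, we have a Lefschetz pencil. It has distinct base points $p_1,\ldots,p_{d^2}$, and all of its members are irreducible. Its total space is the blowup of the plane at the $p_i$, so the classes $p_i-p_j$ span the Mordell--Weil group tensored with $\bQ$. The monodromy is Zariski dense in the symplectic group \cite[Th\'eor\`eme 5.10]{De}, so the generic Jacobian is geometrically simple. The fiber at $t=0$ has toric rank $1$. Its abelian part is the Jacobian $J_0$ of the normalization $\widetilde C$ of $\{F_0=0\}$, which has genus at least $2$.

It suffices to show that the degree zero divisors supported on the $p_i$ inject into $J_0(\Kbar)\otimes\bQ$. By the uniform position principle \cite[Chapter III, \S1]{ACGH} and Hilbert's irreducibility theorem, the Galois group of $K$ permutes the $p_i$ as the full symmetric group when $F_1$ lies outside a thin set. The degree zero divisors with rational coefficients then form an irreducible representation. So the map to $J_0(\Kbar)\otimes\bQ$ is either injective or zero.

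Suppose it is zero. Then $d^2p_1-dH$ is torsion on $\widetilde C$, where $H$ is the class of a line. So the height of $p_1$ is bounded in terms of $F_0$. The degree of $p_1$ over $K$ is at most $d^2$, so $p_1$ belongs to a finite set which depends only on $F_0$ and $K$. The forms $F_1$ which vanish at a point of that set lie in a proper closed subset.
\end{proof}

\end{document}
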